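\documentclass[12pt, a4paper, reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\Hd}{\dot H^1}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\id}{\mathbf{id}}
\newcommand{\lmax}{\lambda_{\max}}
\newcommand{\lmin}{\lambda_{\min}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Drag anisotropy in three dimensions]{Optimal drag anisotropy of rigid obstacles in a three-dimensional Stokes flow}
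\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}{\scriptsize
A rigid obstacle translates in an unbounded 3D Stokes fluid. A thin needle meets almost twice as much drag broadside as lengthwise. We prove that no shape does better: for every compact obstacle of positive capacity, the largest eigenvalue of the resistance matrix is strictly less than twice the smallest. Consequently the supremum of the glide angles of steadily falling bodies is $\arcsin(1/3)$, and no obstacle attains it. The obstacle may be rough or disconnected. The force is therefore computed inside the fluid, and is then estimated through the capacities of the shadows of the obstacle.

\vskip.5cm

\noindent {\it Mathematics subject classification 2020}: 76D07, 49Q10, 31B15, 35Q35

\noindent {\it Keywords}: Stokes, resistance matrix, drag anisotropy, sedimentation, capacity}
\end{abstract}

\maketitle

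\section{Introduction}

This paper is about how strongly the drag of a rigid obstacle can depend on the direction in which it moves. Let an obstacle $E\subset\R^3$ translate with velocity $b$ through an incompressible viscous fluid at rest at infinity. If inertia is neglected and the viscosity is normalized to $1$, the velocity $u$ and the pressure $p$ solve
\begin{equation}\label{eq.stokes}
\left\{\begin{array}{ll}
-\Delta u+\nabla p=0,\quad \dive u=0 & \mbox{outside }E,\\[2mm]
u=b & \mbox{on }\p E,\\[2mm]
u\to0 & \mbox{as }|x|\to\infty .
\end{array}\right.
\end{equation}
With $\sigma:=2e(u)-p\,\id$ the stress and $\nu$ the outer normal to $E$, the force needed to maintain the motion is
\begin{equation}\label{eq.force}
K_Eb:=-\int_{\p E}\sigma\nu\,d\HH^2 .
\end{equation}
The {\it resistance matrix} $K_E$ is symmetric and positive definite \cite{Brenner,HB}. The ratio $\lmax(K_E)/\lmin(K_E)$ of its extreme eigenvalues is the {\it drag anisotropy} of $E$. It depends on the shape of $E$ but not on its size.

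The anisotropy is $1$ for a ball and $3/2$ for a flat disk, and it tends to $2$ for a thinner and thinner needle. This last number is a basic constant of slow viscous flow. It governs the thrust of a flagellum in resistive force theory \cite{GH,LP}, and it is the reason why a settling rod never strays more than about $19.5^\circ$ from the vertical. One is thus led to a shape optimization problem: {\it can some obstacle, however intricate, have an anisotropy larger than that of the needle?}

The question belongs to the folklore of the subject. We know of no place where it is stated as a formal conjecture, and of no answer to it for general shapes. For ellipsoids the answer is negative by Oberbeck's formula \cite{Oberbeck}. Batchelor \cite{Batchelor} and Cox \cite{Cox} derived the limit $2$ for straight slender bodies by asymptotic expansions. The closest rigorous work known to us is that of Weinberger \cite{Weinberger}. He bounded settling speeds by variational principles, and proved that the ratio is close to $2$ for a large class of slender bodies. More recently, individual entries of the resistance tensor have been optimized numerically \cite{MIP}, and the constraints that symmetry imposes on them have been classified \cite{Moreau}.

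We answer the question for all obstacles. Theorem \ref{thm.main} states that
\begin{equation}\label{eq.main}
\lmax(K_E)<2\,\lmin(K_E)\qquad\mbox{for every compact }E\subset\R^3\mbox{ of positive capacity.}
\end{equation}
The constant $2$ cannot be lowered. Neither connectedness nor symmetry is assumed, so rigid clusters, porous aggregates and plates are all covered. In Theorem \ref{thm.glide} we deduce that the lift-to-drag ratio of a translating obstacle is always less than $1/(2\sqrt2)$, and that this bound is optimal.

\medskip

Our starting point is an idea of Francfort, Giacomini and Weady \cite{FGW}, who optimize the velocity of force-free obstacles in a planar flow. They allow any compact set of positive capacity as an obstacle, and use velocity fields that are rigid in a neighborhood of it. The traction on $\p E$ then has no meaning. However, the stress is divergence free, so the force can be computed elsewhere; they compute it on the wall of a container. In Section \ref{sec.setting} we adopt this setting, but we move the force to a layer of fluid arbitrarily close to $E$. This produces a {\it smooth} force density which has the correct resultant, and whose Stokes energy is at most the dissipation (Proposition \ref{prop.layer}). The pressure, which is hard to control near a rough set, does not appear in that estimate.

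In Section \ref{sec.shadows} we project the force density along straight lines. Its energy is bounded below by an average of electrostatic energies on the planar shadows of $E$. Since projections decrease capacity, the drag in the direction $\vec e_1$ is at most twice an average of scalar Dirichlet integrals (Proposition \ref{prop.average}). In Section \ref{sec.two} we build test functions for those integrals out of a flow in the direction $\vec e_3$, and we show that their average energy is less than the dissipation of that flow. Section \ref{sec.example} contains examples and a conjecture.

Three tools come from elsewhere. The decrease of capacity under contractions is classical \cite[Chapter II]{Landkof}. So is the link between homogeneous Fourier multipliers and means over great circles \cite{Koldobsky}. Finally, our averaging over shadows is dual to a superposition of straight pipe flows, such as the Mikado flows of Daneri and Sz\'ekelyhidi \cite{DS}.

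Two limitations should be kept in mind. The fluid fills all of $\R^3$, so that walls play no role. Also, \eqref{eq.main} concerns translations; we make no claim about the rotational or coupling blocks of the resistance tensor.

\medskip

As for notation, $(\vec e_1,\vec e_2,\vec e_3)$ is an orthonormal basis of $\R^3$, and $x':=(x_1,x_2,0)$, $\nabla':=(\p_1,\p_2,0)$. We write $e(u)$ for the symmetrized gradient and $\|\cdot\|$ for the norm of $L^2(\R^3)$. The space $\Hd$ consists of the functions or vector fields in $L^6(\R^3)$ with gradient in $L^2(\R^3)$, and is normed by $\|\nabla\cdot\|$. The Fourier transform is $\hat g(k):=\int e^{-ik\cdot x}g(x)\,dx$, and $\Pi_k$ is the orthogonal projection onto $k^\perp$.

The capacity of a compact set $S$ is
$$
\capa(S):=\inf\{\|\nabla\psi\|^2:\ \psi\in\Hd,\ \psi=1\mbox{ a.e. in a neighborhood of }S\},
$$
and the energy of a signed measure $\lambda$ is $I(\lambda):=\iint(4\pi|x-y|)^{-1}d\lambda(x)\,d\lambda(y)$. We use the following classical facts \cite[Chapters I and II]{Landkof}.
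\begin{itemize}
\item[(P1)] The quadratic form $I$ is positive definite on measures of finite energy, and such measures do not charge sets of zero capacity.
\item[(P2)] $1/\capa(S)$ is the infimum of $I$ over the probability measures on $S$.
\item[(P3)] There is a measure $\mu_S\ge0$ on $S$ whose potential $\phi_S:=(4\pi|\cdot|)^{-1}*\mu_S$ belongs to $\Hd$ and equals $1$ on $S$ outside a set of zero capacity. Moreover $I(\mu_S)=\|\nabla\phi_S\|^2=\mu_S(S)=\capa(S)$.
\end{itemize}

\section{The resistance of a compact obstacle}\label{sec.setting}

We first recall two properties of $K_E$ for a regular obstacle. Neither involves $\p E$, and together they dictate the definition for a general one.

\subsection{Regular obstacles}
Let $E$ be the closure of a bounded Lipschitz domain with connected complement, and extend $u$ by $b$ inside $E$. By the principle of minimum dissipation \cite{HP}, $b\cdot K_Eb=\|\nabla u\|^2$ is the least value of $\|\nabla v\|^2$ among divergence free fields $v\in\Hd$ equal to $b$ on $E$. For such an obstacle, the smooth compactly supported fields of this kind that equal $b$ near $E$ are dense in that class \cite[Chapter III]{Galdi}.

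Next, let $\chi\in C_c^\infty(\R^3)$ equal $1$ near $E$. Since $\dive\sigma=0$ in the fluid, \eqref{eq.force} can be rewritten as
\begin{equation}\label{eq.layer0}
K_Eb=\int_{\R^3\setminus E}\sigma\nabla\chi\,dx .
\end{equation}

\subsection{Arbitrary obstacles}
From now on we only require that
\begin{equation}\label{eq.domain}
E\subset\R^3\mbox{ is compact and }\capa(E)>0 .
\end{equation}
Following \cite{FGW}, we set for $b\in\R^3$
$$
\A_{E,b}:=\{v\in C_c^\infty(\R^3;\R^3):\ \dive v=0,\ v=b\mbox{ in a neighborhood of }E\},
$$
and we let $H_{E,b}$ be the closure of $\A_{E,b}$ in $\Hd$. The set $\A_{E,b}$ contains $\frac12\curl(\chi\,b\wedge x)$, so $H_{E,b}$ is a closed affine space parallel to $H_{E,0}$. Its element of least norm $u_b$ is orthogonal to $H_{E,0}$ and depends linearly on $b$. We define the symmetric matrix $K_E$ by
$$
b'\cdot K_Eb:=\int_{\R^3}\nabla u_b\cdot\nabla u_{b'}\,dx,
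\qquad\mbox{so that}\qquad
b\cdot K_Eb=\inf_{v\in\A_{E,b}}\|\nabla v\|^2 .
$$
For a regular obstacle this is the matrix in \eqref{eq.force}. If $|b|=1$ and $v\in\A_{E,b}$, then $v\cdot b=1$ near $E$. Hence
\begin{equation}\label{eq.lower}
K_E\ge\capa(E)\,\id ,
\end{equation}
and $K_E$ is positive definite.

For $f\in C_c^\infty(\R^3;\R^3)$ we introduce the energy of the Stokes flow driven by $f$ in the whole space,
$$
\|f\|_*^2:=\frac1{(2\pi)^3}\int_{\R^3}\frac{|\Pi_k\hat f(k)|^2}{|k|^2}\,dk .
$$
The next proposition shows that \eqref{eq.layer0} survives, and that its integrand has controlled energy.

\begin{proposition}[\bf Moving the force into the fluid]\label{prop.layer}
Assume \eqref{eq.domain}. For every $b\in\R^3$ and every open set $U\supset E$, there exists $f\in C_c^\infty(U;\R^3)$ such that
$$
\int_{\R^3}f\,dx=K_Eb\qquad\mbox{and}\qquad\|f\|_*^2\le b\cdot K_Eb .
$$
\end{proposition}

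\begin{proof}
The field $u:=u_b$ is orthogonal to all divergence free fields in $C_c^\infty(\R^3\setminus E;\R^3)$. By de Rham's theorem there is a distribution $p$ on $\R^3\setminus E$ with $\Delta u=\nabla p$ there. Since $p$ is harmonic, $u$ and $p$ are smooth in $\R^3\setminus E$, and $\sigma:=2e(u)-p\,\id$ is divergence free in that set.

Take $\chi\in C_c^\infty(U)$ with $0\le\chi\le1$ and $\chi=1$ near $E$. The tensor $(1-\chi)\sigma$, extended by $0$ on $E$, is smooth on $\R^3$. Put
$$
f:=-\dive\big((1-\chi)\sigma\big)=\sigma\nabla\chi\in C_c^\infty(U;\R^3).
$$
For every divergence free $v\in C_c^\infty(\R^3;\R^3)$, the pressure drops out of the integration by parts:
\begin{equation}\label{eq.fv}
\int_{\R^3}f\cdot v\,dx=2\int_{\R^3}(1-\chi)\,e(u)\cdot e(v)\,dx .
\end{equation}
Recall that $2\int e(v)\cdot e(w)\,dx=\int\nabla v\cdot\nabla w\,dx$ for divergence free $v,w\in\Hd$.

First choose $v$ equal to a constant $b'$ near $\supp\chi$. Then $\chi e(v)=0$ and $v-u_{b'}\in H_{E,0}$, so \eqref{eq.fv} gives $b'\cdot\int f\,dx=b'\cdot K_Eb$.

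For a general $v$, \eqref{eq.fv} gives $|\int f\cdot v\,dx|\le\|\nabla u\|\,\|\nabla v\|$. This inequality extends to all divergence free $v\in\Hd$. Indeed, those whose Fourier transform is in $C_c^\infty(\R^3\setminus\{0\})$ are dense, and each of them is the curl of a Schwartz field, which can be cut off. Choosing $\hat v=\Pi_k\hat f/|k|^2$ we obtain $\|f\|_*\le\|\nabla u\|$.
\end{proof}

\section{Estimating the drag through shadows}\label{sec.shadows}

In this section we bound the drag by Dirichlet integrals of {\it scalar} functions equal to $1$ near $E$. These functions are not subject to any incompressibility constraint.

For $\theta\in[0,2\pi)$ and $\tau\in\R$ we set
\begin{equation}\label{eq.param}
\begin{gathered}
\eta:=(\cos\theta,\sin\theta,0),\qquad \eta^\perp:=(-\sin\theta,\cos\theta,0),\\
c:=\sqrt{6/5}\;\tau,\qquad \delta:=\frac85+c^2,\qquad \xi:=\eta+c\,\vec e_3 .
\end{gathered}
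\end{equation}
The vector $\xi$ is the direction in which the shadow is cast. For $\psi\in\Hd$ and real $g\in C_c^\infty(\R^3)$, let
\begin{align*}
\D_{\theta,\tau}(\psi)&:=\int_{\R^3}\Big(|\nabla'\psi+c\,\p_3\psi\;\eta|^2+\delta\,|\p_3\psi|^2\Big)\,dx,\\
J_{\theta,\tau}(g)&:=\frac1{8\pi^2}\int_{\R^2}\frac{\big|\hat g\big(\ell\,\eta^\perp+q\,(\vec e_3-c\,\eta)\big)\big|^2}{\sqrt{\ell^2+\delta q^2}}\,d\ell\,dq .
\end{align*}

\subsection{A single shadow}

\begin{lemma}\label{lem.shadow}
Let $U\subset\R^3$ be open, let $g\in C_c^\infty(U)$ be real, and let $\psi\in\Hd$ equal $1$ a.e. in $U$. Then, for all $\theta$ and $\tau$,
$$
\Big(\int_{\R^3}g\,dx\Big)^2\le\D_{\theta,\tau}(\psi)\,J_{\theta,\tau}(g).
$$
\end{lemma}

\begin{proof}
We first treat an orthogonal projection, and then change variables.

\vskip10pt\noindent{\bf Step 1: The orthogonal projection.} We claim that
\begin{equation}\label{eq.orth}
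\Big(\int_{\R^3}g\,dx\Big)^2\le\|\nabla\psi\|^2\;\frac1{8\pi^2}\int_{\R^2}\frac{|\hat g(0,k_2,k_3)|^2}{\sqrt{k_2^2+k_3^2}}\,dk_2\,dk_3 .
\end{equation}
Let $S:=\supp g$ and let $S'$ be its orthogonal projection onto the plane $\{x_1=0\}$. Send each point of $S'$ to the point of $S$ above it with least first coordinate. This Borel map does not decrease distances, so it sends a probability measure on $S'$ to a probability measure on $S$ of no larger energy. By (P2),
$$
\capa(S')\le\capa(S)\le\|\nabla\psi\|^2 .
$$
Let $\lambda$ be the signed measure on $S'$ with planar density $\int g\,dx_1$. This density is bounded, so $\lambda$ has finite energy. By (P1) and (P3),
$$
\Big(\int_{\R^3}g\,dx\Big)^2=\Big(\int\phi_{S'}\,d\lambda\Big)^2\le I(\mu_{S'})\,I(\lambda)=\capa(S')\,I(\lambda).
$$
The planar Fourier transform of $1/|x|$ is $2\pi/|k|$, and that of the density of $\lambda$ is $\hat g(0,k_2,k_3)$. Thus $I(\lambda)$ is the last factor in \eqref{eq.orth}, and the claim follows.

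\vskip10pt\noindent{\bf Step 2: A change of variables.} Consider the linear map
$$
\Lambda x:=\big(\sqrt\delta\;x\cdot\eta,\ \sqrt\delta\;x\cdot\eta^\perp,\ x_3-c\,x\cdot\eta\big),\qquad\det\Lambda=\delta .
$$
Apply \eqref{eq.orth} in $\Lambda U$ to $\tilde g:=\delta^{-1}g\circ\Lambda^{-1}$ and $\tilde\psi:=\psi\circ\Lambda^{-1}$. We have $\int\tilde g\,dx=\int g\,dx$ and
$$
\nabla\tilde\psi\circ\Lambda=\big(\delta^{-1/2}(\eta\cdot\nabla\psi+c\,\p_3\psi),\ \delta^{-1/2}\eta^\perp\cdot\nabla\psi,\ \p_3\psi\big),
$$
so that $\|\nabla\tilde\psi\|^2=\D_{\theta,\tau}(\psi)$. The Fourier transform of $\tilde g$ at $(0,k_2,k_3)$ is $\hat g(\sqrt\delta\,k_2\,\eta^\perp+k_3(\vec e_3-c\,\eta))$. With $\ell=\sqrt\delta\,k_2$ and $q=k_3$, the last factor in \eqref{eq.orth} becomes $J_{\theta,\tau}(g)$.
\end{proof}

\subsection{Averaging over the shadows}
We use two probability averages of a function $G(\theta,\tau)$:
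$$
\E[G]:=\frac1{2\pi}\int_0^{2\pi}\frac8{3\pi}\int_\R G(\theta,\tau)\,\frac{d\tau}{(1+\tau^2)^3}\,d\theta,
\qquad
\langle G\rangle:=\E[2\cos^2\theta\;G].
$$

\begin{proposition}[\bf The shadow bound]\label{prop.average}
Assume \eqref{eq.domain}, and let $U\supset E$ be open. Let $(\theta,\tau)\mapsto\psi_{\theta,\tau}\in\Hd$ be a continuous family of functions equal to $1$ a.e. in $U$. Then
$$
\vec e_1\cdot K_E\vec e_1\le2\,\big\langle\D_{\theta,\tau}(\psi_{\theta,\tau})\big\rangle .
$$
\end{proposition}

\begin{proof}
The main point, proved in the first two steps, is that
\begin{equation}\label{eq.EJ}
\E\big[J_{\theta,\tau}(f\cdot\xi)\big]\le\|f\|_*^2\qquad\mbox{for every }f\in C_c^\infty(\R^3;\R^3).
\end{equation}

\vskip10pt\noindent{\bf Step 1: The average as a Fourier multiplier.} For $k'\ne0$ put
$$
\kappa:=\frac{k_3}{|k'|},\qquad
e_T:=\vec e_3\wedge\frac{k'}{|k'|},\qquad
e_P:=\frac1{\sqrt{1+\kappa^2}}\Big(\vec e_3-\kappa\frac{k'}{|k'|}\Big).
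$$
The vectors $e_T,e_P$ form an orthonormal basis of $k^\perp$.

Fix $\tau$, and consider the map $(\theta,\ell,q)\mapsto k=\ell\,\eta^\perp+q(\vec e_3-c\,\eta)$. Up to null sets, it covers $\{c^2\kappa^2<1\}$ twice, with Jacobian $|\ell|=|k'|\sqrt{1-c^2\kappa^2}$. At the two preimages of $k$,
$$
\xi=c\sqrt{1+\kappa^2}\;e_P\pm\sqrt{1-c^2\kappa^2}\;e_T,
\qquad
\ell^2+\delta q^2=|k'|^2\Big(1+\frac85\kappa^2\Big).
$$
When the two values of $|\hat f\cdot\xi|^2$ are added, the mixed terms cancel. Therefore
\begin{equation}\label{eq.mult}
\E\big[J_{\theta,\tau}(f\cdot\xi)\big]=\frac1{(2\pi)^3}\int_{\R^3}
\frac{\Psi_T\,|\hat f\cdot e_T|^2+\Psi_P\,|\hat f\cdot e_P|^2}{|k'|^2\sqrt{1+\frac85\kappa^2}}\,dk,
\end{equation}
where, with $y:=\frac65\kappa^2$,
\begin{align*}
\Psi_T&:=\frac8{3\pi}\int_{\{y\tau^2<1\}}\sqrt{1-y\tau^2}\;\frac{d\tau}{(1+\tau^2)^3},\\
\Psi_P&:=\frac65(1+\kappa^2)\,\frac8{3\pi}\int_{\{y\tau^2<1\}}\frac{\tau^2}{\sqrt{1-y\tau^2}}\;\frac{d\tau}{(1+\tau^2)^3}.
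\end{align*}

\vskip10pt\noindent{\bf Step 2: Bounding the multiplier.} Substitute $\tau=N^{-1/2}\sin\alpha$, where $N:=y+\cos^2\alpha$ and $|\alpha|<\pi/2$. Then
$$
1+\tau^2=\frac{1+y}N,\qquad1-y\tau^2=\frac{(1+y)\cos^2\alpha}N,\qquad d\tau=\frac{(1+y)\cos\alpha}{N^{3/2}}\,d\alpha .
$$
The two integrals become $(1+y)^{-3/2}\int N\cos^2\alpha\,d\alpha$ and $(1+y)^{-5/2}\int N\sin^2\alpha\,d\alpha$. Writing $z:=\kappa^2$, we find
$$
\Psi_T=\frac{1+\frac85z}{(1+\frac65z)^{3/2}},\qquad
\Psi_P=\frac{(1+z)(\frac25+\frac{48}{25}z)}{(1+\frac65z)^{5/2}} .
$$
We have $\Psi_P\le\Psi_T$, because
$$
(1+z)\big(\tfrac25+\tfrac{48}{25}z\big)=\tfrac25+\tfrac{58}{25}z+\tfrac{48}{25}z^2
\le1+\tfrac{14}5z+\tfrac{48}{25}z^2=\big(1+\tfrac85z\big)\big(1+\tfrac65z\big).
$$
Moreover $(1+\frac85z)(1+z)^2\le(1+\frac65z)^3$ by the inequality of arithmetic and geometric means. This says that
$$
\frac{\Psi_T}{|k'|^2\sqrt{1+\frac85z}}\le\frac1{|k'|^2(1+z)}=\frac1{|k|^2}.
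$$
Inserting both bounds in \eqref{eq.mult} proves \eqref{eq.EJ}.

\vskip10pt\noindent{\bf Step 3: Conclusion.} Let $f$ be given by Proposition \ref{prop.layer} for $b=\vec e_1$ and the set $U$. Put $F:=\int f\,dx$, so that $F_1=\vec e_1\cdot K_E\vec e_1>0$ and $\|f\|_*^2\le F_1$. Since $\E[2\cos\theta\;\xi]=\vec e_1$, we have $F_1=\E[2\cos\theta\;F\cdot\xi]$. Apply Lemma \ref{lem.shadow} to $g=f\cdot\xi$, and then the Cauchy--Schwarz inequality and \eqref{eq.EJ}:
$$
F_1^2\le\E\big[4\cos^2\theta\;\D_{\theta,\tau}(\psi_{\theta,\tau})\big]\;\E\big[J_{\theta,\tau}(f\cdot\xi)\big]
\le2\,\big\langle\D_{\theta,\tau}(\psi_{\theta,\tau})\big\rangle\,F_1 .
$$
Dividing by $F_1$ gives the result.
\end{proof}

\begin{remark}
The horizontal part of $\D_{\theta,\tau}$ is the usual Dirichlet integral, and $\Psi_T=1$ at horizontal frequencies. Hence Proposition \ref{prop.average} is designed to lose nothing on a thin vertical needle, whose flow varies slowly in $x_3$. Any proof of \eqref{eq.main} must have this feature. The weight $(1+\tau^2)^{-3}$ and the numbers $6/5$ and $8/5$ are one choice that has it and for which all integrals are elementary.
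\hfill\P\end{remark}

\section{Optimization of the anisotropy and of the glide angle}\label{sec.two}

It remains to choose the functions $\psi_{\theta,\tau}$. We build them from the three components of a field in $\A_{E,\vec e_3}$ and from an equilibrium potential.

\subsection{The test functions}
The equilibrium potential is useful because it is generated by a nonnegative measure. This enters through the following lemma.

\begin{lemma}\label{lem.pos}
For $\omega\in\mathbb S^2$ let $\Sigma(\omega):=\omega_3^2\,\big(3\omega_1^2-\omega_2^2+\frac13\omega_3^2\big)$. If $\mu\ge0$ is a compactly supported measure of finite energy, then
$$
\int_{\R^3}\Sigma\Big(\frac k{|k|}\Big)\,\frac{|\hat\mu(k)|^2}{|k|^2}\,dk\ge0 .
$$
\end{lemma}

\begin{proof}
By mollification and dominated convergence, we may assume that $\mu$ is a smooth nonnegative function. Then $\rho(x):=\int\mu(x+y)\mu(y)\,dy$ is nonnegative and even, and $\hat\rho=|\hat\mu|^2$. By one-dimensional Fourier inversion, $\int_0^\infty\hat\rho(s\omega)\,ds=\pi\int_{\omega^\perp}\rho\,d\HH^2$. In polar coordinates, the integral in the statement is therefore
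$$
\pi\int_{\mathbb S^2}\Sigma(\omega)\int_{\omega^\perp}\rho\,d\HH^2\,d\HH^2(\omega)
=2\pi^2\int_{\R^3}\Sigma^\sharp\Big(\frac x{|x|}\Big)\frac{\rho(x)}{|x|}\,dx,
$$
where $\Sigma^\sharp(r)$ is the mean of $\Sigma$ over the great circle orthogonal to the unit vector $r$.

On that circle, the mean of $(a\cdot\omega)^2(a'\cdot\omega)^2$ is $\frac18\big(|\Pi_ra|^2|\Pi_ra'|^2+2(\Pi_ra\cdot\Pi_ra')^2\big)$. Put $m:=r_1^2+r_2^2=1-r_3^2$. The mean of $\omega_j^2\omega_3^2$ is then $\frac18(m+r_j^2(2-3m))$ for $j=1,2$, and that of $\omega_3^4$ is $\frac38m^2$. Consequently
$$
8\,\Sigma^\sharp(r)=2m+(3r_1^2-r_2^2)(2-3m)+m^2=8r_1^2r_3^2+4m\,r_2^2\ge0 .\qedhere
$$
\end{proof}

\begin{proposition}\label{prop.test}
Assume \eqref{eq.domain} and let $v\in\A_{E,\vec e_3}$. There exists $Z\in\Hd$, equal to $1$ a.e. in a neighborhood of $E$, such that $\|\nabla Z\|\le\|\nabla v\|$ and
\begin{equation}\label{eq.test}
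\vec e_1\cdot K_E\vec e_1\le2\,\|\nabla v\|^2-\frac1{100}\,\frac1{(2\pi)^3}\int_{\R^3}\frac{k_3^4}{|k|^2}\,|\hat Z(k)|^2\,dk .
\end{equation}
\end{proposition}

\begin{proof}
The proof has four steps.

\vskip10pt\noindent{\bf Step 1: Construction.} Choose a bounded open set $U\supset E$ with $v=\vec e_3$ on $\overline U$. Let $\mu:=\mu_{\overline U}$ and $\phi:=\phi_{\overline U}$ be as in (P3), and set
$$
Z:=\frac{15\,v_3+2\,\phi}{17},\qquad Y:=\frac8{17}\,(v_3-\phi).
$$
Then $Z=1$ a.e. in $U$, and
\begin{equation}\label{eq.ZY}
v_3=Z+\frac14\,Y,\qquad\phi=Z-\frac{15}8\,Y .
\end{equation}
Since $v_3=1$ on $\overline U$, we have $\int\nabla\phi\cdot\nabla(v_3-\phi)\,dx=\int v_3\,d\mu-\capa(\overline U)=0$. As $Z=\phi+\frac{15}{17}(v_3-\phi)$ and $15^2+8^2=17^2$, it follows that
\begin{equation}\label{eq.pyth}
\|\nabla v\|^2=\|\nabla v_1\|^2+\|\nabla v_2\|^2+\|\nabla Z\|^2+\|\nabla Y\|^2 .
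\end{equation}
With $c$ as in \eqref{eq.param}, define
$$
\psi_{\theta,\tau}:=Z+\beta_1v_1+\beta_2v_2,\qquad
\beta_1:=\frac{21}5\,\frac{c\cos\theta}{4+\tau^2},\qquad
\beta_2:=\frac{36}5\,\frac{c\sin\theta}{4+\tau^2}.
$$
The components $v_1,v_2$ vanish in $U$, so this family is admissible in Proposition \ref{prop.average}.

\vskip10pt\noindent{\bf Step 2: The average energy.} Write $\omega:=k/|k|$, $s:=\omega_3^2$ and $d:=\delta+c^2=\frac85+\frac{12}5\tau^2$. By Plancherel's theorem,
\begin{equation}\label{eq.symbol}
\D_{\theta,\tau}(\psi)=\frac1{(2\pi)^3}\int_{\R^3}\big(1-s+2\omega_3\,c\,\eta\cdot\omega+d\,s\big)\,|\hat\psi|^2\,|k|^2\,dk .
\end{equation}
We need a few averages. We have $\E[\tau^2]=\frac13$, and partial fractions give
$$
\E\Big[\frac{\tau^2}{a^2+\tau^2}\Big]=\frac{a+3}{3(a+1)^3}\qquad(a>0).
$$
Evaluating this identity and its derivative at $a=2$, we get
$$
\E\Big[\frac{\tau^2}{4+\tau^2}\Big]=\frac5{81},\qquad
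\E\Big[\frac{\tau^2}{(4+\tau^2)^2}\Big]=\E\Big[\frac{\tau^4}{(4+\tau^2)^2}\Big]=\frac1{81}.
$$
Also $\langle\cos^2\theta\rangle=\frac34$ and $\langle\sin^2\theta\rangle=\frac14$. Hence
\begin{gather*}
\langle d\rangle=\frac{12}5,\qquad
\langle c\,\eta_1\beta_1\rangle=\frac7{30},\qquad
\langle c\,\eta_2\beta_2\rangle=\frac2{15},\\
\langle\beta_1^2\rangle=\frac{49}{250}<\frac15,\qquad
\langle\beta_2^2\rangle=\frac{24}{125}<\frac15,\qquad
\langle d\,\beta_j^2\rangle=4\,\langle\beta_j^2\rangle<\frac45 .
\end{gather*}
Insert $\psi_{\theta,\tau}$ in \eqref{eq.symbol} and average. The terms that are odd in $\tau$, and those containing $\sin\theta\cos\theta$, have zero mean. Subtracting \eqref{eq.pyth}, we obtain
\begin{equation}\label{eq.Q0}
\big\langle\D_{\theta,\tau}(\psi_{\theta,\tau})\big\rangle-\|\nabla v\|^2\le\frac1{(2\pi)^3}\int_{\R^3}Q_0\,|k|^2\,dk,
\end{equation}
where
\begin{multline*}
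Q_0:=\frac75\,s\,|\hat Z|^2+2\omega_3\re\Big[\overline{\hat Z}\,\Big(\frac7{15}\,\omega_1\hat v_1+\frac4{15}\,\omega_2\hat v_2\Big)\Big]\\
-\frac{4-3s}5\,\big(|\hat v_1|^2+|\hat v_2|^2\big)-|\hat Y|^2 .
\end{multline*}

\vskip10pt\noindent{\bf Step 3: Incompressibility and positivity.} By \eqref{eq.ZY}, the condition $\dive v=0$ reads
$$
\omega_1\hat v_1+\omega_2\hat v_2=-\omega_3\Big(\hat Z+\frac14\hat Y\Big).
$$
Since $\frac7{15}=\frac{16}{15}-\frac35$ and $\frac4{15}=\frac{16}{15}-\frac45$, this turns $Q_0$ into
\begin{multline*}
Q_0=-\frac{11}{15}\,s\,|\hat Z|^2-\frac8{15}\,s\re\big[\overline{\hat Z}\,\hat Y\big]-|\hat Y|^2\\
-2\omega_3\re\Big[\overline{\hat Z}\,\Big(\frac35\,\omega_1\hat v_1+\frac45\,\omega_2\hat v_2\Big)\Big]
-\frac{4-3s}5\,\big(|\hat v_1|^2+|\hat v_2|^2\big).
\end{multline*}
Write $\omega_1^2=t(1-s)$ and $\omega_2^2=(1-t)(1-s)$ with $t\in[0,1]$. Completing the squares in $\hat v_1$ and $\hat v_2$, we see that the second line is at most
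$$
s\,|\hat Z|^2\,\frac{(16-7t)(1-s)}{5(4-3s)}\le s\,|\hat Z|^2\,\frac{16-7t}{20}\Big(1-\frac s4\Big).
$$
Here we used $16(1-s)\le(4-3s)(4-s)$.

Next, $\Sigma(\omega)=s\,S$ with $S:=(4t-1)(1-s)+\frac s3$, and $\hat\mu=|k|^2\hat\phi$. By Lemma \ref{lem.pos} and \eqref{eq.ZY}, inequality \eqref{eq.Q0} remains true if we add
$$
\frac1{15}\,s\,S\,\Big|\hat Z-\frac{15}8\hat Y\Big|^2
$$
to $Q_0$. Altogether, \eqref{eq.Q0} holds with $Q_0$ replaced by
$$
Q:=-s\,P\,|\hat Z|^2-2s\,\Gamma\re\big[\overline{\hat Z}\,\hat Y\big]-R\,|\hat Y|^2,
$$
where
$$
P:=\frac{11}{15}-\frac{16-7t}{20}\Big(1-\frac s4\Big)-\frac S{15},\qquad
\Gamma:=\frac4{15}+\frac S8,\qquad
R:=1-\frac{15}{64}\,s\,S .
$$

\vskip10pt\noindent{\bf Step 4: The sign of $Q$.} We claim that, for all $s,t\in[0,1]$ and all complex values of $\hat Z$ and $\hat Y$,
\begin{equation}\label{eq.Qneg}
Q\le-\frac{s^2}{200}\,|\hat Z|^2 .
\end{equation}
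The form $Q$ is affine in $t$, so only $t=0$ and $t=1$ need to be checked. If $R>0$, then $Q\le-s\,(P-s\Gamma^2/R)\,|\hat Z|^2$. It thus suffices to show in both cases that $R>0$ and $P-s\Gamma^2/R\ge s/200$.

For $t=0$ we have $S=\frac43s-1\in[-1,\frac13]$. Hence
$$
P=\frac s9,\qquad0\le\Gamma\le\frac{37}{120},\qquad R\ge\frac{59}{64}.
$$
So $\Gamma^2/R\le\frac{1369}{13275}<0.104$, which is less than $\frac19-\frac1{200}$.

For $t=1$ we have $S=3-\frac83s$, and $s\,S\le\frac{27}{32}$. Hence
$$
P=\frac1{12}+\frac{209}{720}\,s\ge\frac1{12}+\frac29\,s,\qquad
0\le\Gamma=\frac{77}{120}-\frac s3\le\frac{2-s}3,\qquad
R\ge1-\frac{405}{2048}>\frac45 .
$$
Then $s\Gamma^2/R\le\frac5{36}\,s(2-s)^2\le\frac59s-\frac5{12}s^2$, and
$$
P-\frac{s\Gamma^2}R\ge\frac1{12}-\frac s3+\frac5{12}s^2=\frac1{60}+\frac5{12}\Big(s-\frac25\Big)^2\ge\frac1{60}.
$$
This proves \eqref{eq.Qneg}.

Since $s^2|k|^2=k_3^4/|k|^2$, inequality \eqref{eq.test} follows from \eqref{eq.Qneg}, Step 3 and Proposition \ref{prop.average}. The bound $\|\nabla Z\|\le\|\nabla v\|$ is contained in \eqref{eq.pyth}.
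\end{proof}

\begin{remark}
Each ingredient of $\psi_{\theta,\tau}$ has a role. With $v_3$ alone, the average in Step 2 would exceed the dissipation by about $\frac25s\,|\hat v_3|^2$ at nearly horizontal frequencies. The components $v_1,v_2$ remove that excess, except for an amount $\frac1{15}s\,|\hat Z|^2$ near the plane $\{k_1=0\}$. Lemma \ref{lem.pos} shows that the spectrum of a nonnegative measure cannot sit at these bad frequencies only.
\hfill\P\end{remark}

\subsection{The optimal anisotropy}
We can now prove \eqref{eq.main}.

\begin{theorem}[\bf The factor two]\label{thm.main}
For every compact set $E\subset\R^3$ with $\capa(E)>0$,
$$
\lmax(K_E)<2\,\lmin(K_E).
$$
Every number in $[1,2)$ is the anisotropy of some spheroid. In particular, the supremum of the anisotropy over all obstacles is $2$, and it is not attained.
\end{theorem}

\begin{proof}
Choose the orthonormal basis so that $\vec e_1$ and $\vec e_3$ are eigenvectors of $K_E$ for $\lmax$ and $\lmin$ respectively. Take $v^n\in\A_{E,\vec e_3}$ with $\|\nabla v^n\|^2\to\lmin$, and let $Z^n$ be the functions given by Proposition \ref{prop.test}. Passing to the limit in \eqref{eq.test} gives $\lmax\le2\lmin$.

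Suppose that equality holds. Then \eqref{eq.test} forces $(k_3/|k|)^2\,|k|\hat Z^n\to0$ in $L^2(\R^3)$. The sequence $|k|\hat Z^n$ is bounded in $L^2(\R^3)$, and $k_3\ne0$ almost everywhere. Hence $Z^n\rightharpoonup0$ weakly in $\Hd$. By Mazur's lemma, finite convex combinations of the $Z^n$ converge strongly to $0$. Each of them equals $1$ a.e. in a neighborhood of $E$, so $\capa(E)=0$. This is a contradiction.

The statement about spheroids is verified in Section \ref{sec.example}.
\end{proof}

\subsection{Velocity optimization}
For $b\ne0$, let $\gamma(E,b)\in[0,\pi/2)$ be the angle between the velocity $b$ and the force $K_Eb$. Thus $\tan\gamma(E,b)$ is the lift-to-drag ratio.

\begin{theorem}[\bf The optimal glide angle]\label{thm.glide}
For every $E$ satisfying \eqref{eq.domain} and every $b\ne0$,
$$
\sin\gamma(E,b)<\frac13,\qquad\mbox{that is,}\qquad\tan\gamma(E,b)<\frac1{2\sqrt2}.
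$$
The supremum of $\gamma(E,b)$ over all such $E$ and $b$ is $\arcsin(1/3)$.
\end{theorem}

\begin{proof}
Put $a:=\frac12(\lmax+\lmin)$ and $h:=\frac12(\lmax-\lmin)$, so that $|K_Eb-ab|\le h|b|$. The distance from $ab$ to the line spanned by $K_Eb$ is $a|b|\sin\gamma(E,b)$. Hence $\sin\gamma(E,b)\le h/a$, and $h/a<1/3$ by Theorem \ref{thm.main}.

In the eigenbasis used above, the vector $b=\sqrt{\lmin}\,\vec e_1+\sqrt{\lmax}\,\vec e_3$ gives $\cos\gamma=\sqrt{\lmax\lmin}/a$, that is, $\sin\gamma=h/a$. Along spheroids whose anisotropy tends to $2$, this tends to $1/3$.
\end{proof}

\begin{remark}
Consider a steady fall under gravity in the sense of \cite{Weinberger}, in which the fluid balances the net weight $W\neq0$ of the body and its moment. The angular velocity of such a fall is vertical. If it is not zero, the body performs a screw motion about a vertical axis and has no net sideways drift. If it is zero, the velocity solves $K_Eb=W$, and Theorem \ref{thm.glide} applies. Thus, whatever its shape and mass distribution, a steadily falling body has a mean horizontal drift of less than $1/(2\sqrt2)$ per unit of height lost. Homogeneous spheroids fall without rotating in every orientation, so this bound is optimal.
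\hfill\P\end{remark}

\begin{remark}
The planar problems of \cite{FGW} have optimizers, and a segment is an admissible obstacle there because it has positive capacity. In $\R^3$ a segment has zero capacity. Theorems \ref{thm.main} and \ref{thm.glide} show that no other compact set, however irregular, can take its place as an optimizer.
\hfill\P\end{remark}

\section{Two explicit families}\label{sec.example}

We end with two classical families of obstacles for which the drag is known.

The first is that of ellipsoids. For semi-axes $a_1,a_2,a_3$ along the coordinate directions, put $\Delta(s):=\prod_j(a_j^2+s)^{1/2}$ and
$$
L:=\int_0^\infty\frac{ds}{\Delta(s)},\qquad
L_j:=\int_0^\infty\frac{a_j^2}{a_j^2+s}\,\frac{ds}{\Delta(s)} .
$$
An integration by parts shows that $L_1+L_2+L_3=L$. Oberbeck's formula \cite{Oberbeck} (see also \cite{HB}) states that $K_E$ is diagonal, with entries $16\pi/(L+L_j)$. Take $a_1=a_2=\varepsilon\le1$ and $a_3=1$. Then
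$$
\frac{\vec e_1\cdot K_E\vec e_1}{\vec e_3\cdot K_E\vec e_3}=\frac{2L-2L_1}{L+L_1}.
$$
This ratio is continuous in $\varepsilon$ and equals $1$ at $\varepsilon=1$. As $\varepsilon\to0$ we have $L\to\infty$, while $L_1\le\int_0^\infty\varepsilon^2(\varepsilon^2+s)^{-2}ds=1$. So the ratio tends to $2$ and takes every value in $[1,2)$, which completes the proof of Theorem \ref{thm.main}.

The second is that of flat plates. Let $E\subset\{x_3=0\}$ be the closure of a smooth bounded planar domain. As observed by Roscoe \cite{Roscoe}, the solution of \eqref{eq.stokes} for $b=\vec e_3$ is
$$
u=\phi_E\,\vec e_3-x_3\nabla\phi_E,\qquad p=-2\,\p_3\phi_E ,
$$
and its behavior at infinity gives $\vec e_3\cdot K_E\vec e_3=2\capa(E)$. Thus all flat plates, whatever their outline, have the same ratio of broadside drag to capacity.

An ellipsoid has capacity $8\pi/L$, so its drag in any direction is at most twice its capacity. The two families therefore suggest the following conjecture, which we have not been able to prove. In view of \eqref{eq.lower}, it would give another proof that the anisotropy is at most $2$.

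\medskip

\noindent
Every compact set $E\subset\R^3$ satisfies $K_E\le2\capa(E)\,\id$. In other words, among obstacles of given capacity, flat plates moving broadside have the largest drag.

\begin{thebibliography}{99}

\bibitem{Batchelor} G.K. Batchelor, Slender-body theory for particles of arbitrary cross-section in Stokes flow, {\it J. Fluid Mech.} 44 (1970), 419--440.

\bibitem{Brenner} H. Brenner, The Stokes resistance of an arbitrary particle, {\it Chem. Eng. Sci.} 18 (1963), 1--25.

\bibitem{Cox} R.G. Cox, The motion of long slender bodies in a viscous fluid. Part 1. General theory, {\it J. Fluid Mech.} 44 (1970), 791--810.

\bibitem{DS} S. Daneri and L. Sz\'ekelyhidi Jr., Non-uniqueness and h-principle for H\"older-continuous weak solutions of the Euler equations, {\it Arch. Ration. Mech. Anal.} 224 (2017), 471--514.

\bibitem{FGW} G.A. Francfort, A. Giacomini and S. Weady, Velocity optimization of self-equilibrated obstacles in a two-dimensional viscous flow, arXiv preprint, August 2025.

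\bibitem{Galdi} G.P. Galdi, {\it An Introduction to the Mathematical Theory of the Navier--Stokes Equations. Steady-State Problems}, 2nd ed., Springer, 2011.

\bibitem{GH} J. Gray and G.J. Hancock, The propulsion of sea-urchin spermatozoa, {\it J. Exp. Biol.} 32 (1955), 802--814.

\bibitem{HB} J. Happel and H. Brenner, {\it Low Reynolds Number Hydrodynamics}, Martinus Nijhoff, 1983.

\bibitem{HP} R. Hill and G. Power, Extremum principles for slow viscous flow and the approximate calculation of drag, {\it Quart. J. Mech. Appl. Math.} 9 (1956), 313--319.

\bibitem{Koldobsky} A. Koldobsky, {\it Fourier Analysis in Convex Geometry}, American Mathematical Society, 2005.

\bibitem{Landkof} N.S. Landkof, {\it Foundations of Modern Potential Theory}, Springer, 1972.

\bibitem{LP} E. Lauga and T.R. Powers, The hydrodynamics of swimming microorganisms, {\it Rep. Prog. Phys.} 72 (2009), 096601.

\bibitem{Moreau} C. Moreau, The Stokes resistance of an arbitrary particle: a classification of hydrodynamic symmetries, arXiv:2608.23907.

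\bibitem{MIP} C. Moreau, K. Ishimoto and Y. Privat, Shapes optimising grand resistance tensor entries for a rigid body in a Stokes flow, arXiv:2207.06023.

\bibitem{Oberbeck} A. Oberbeck, Ueber station\"are Fl\"ussigkeitsbewegungen mit Ber\"ucksichtigung der inneren Reibung, {\it J. Reine Angew. Math.} 81 (1876), 62--80.

\bibitem{Roscoe} R. Roscoe, The flow of viscous fluids round plane obstacles, {\it Philos. Mag.} 40 (1949), 338--351.

\bibitem{Weinberger} H.F. Weinberger, Variational properties of steady fall in Stokes flow, {\it J. Fluid Mech.} 52 (1972), 321--344.

\end{thebibliography}

\end{document}
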